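\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[Optimal eigenvalue bounds from few subsets]{Optimal bounds for higher eigenvalues of the Laplacian from few separated subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Funano bounded the $k$th eigenvalue of the Laplacian on a space of nonnegative Ricci curvature in terms of $l+1\le k+1$ separated subsets, at the cost of a factor exponential in $k-l$. We find the optimal bound, up to a universal constant, for all $k$, $l$ and all volumes. We also prove the dimension-free inequalities $\lambda_k\le C(k/l)^2\lambda_l$ and $\lambda_{k+1}\le 4\lambda_k$. The last one confirms a conjecture of Funano with the best constant. The results hold on every $\RCD(0,\infty)$ probability space and extend to negative lower curvature bounds.
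\end{abstract}

\maketitle

\section{Introduction}

Large subsets lying far apart force the Laplacian to have small eigenvalues. In general $l+1$ subsets control only $l$ nontrivial eigenvalues, but under a lower Ricci curvature bound they control all of them. We determine the order of this control. Throughout, $K\ge0$, and $(X,d,\mu)$ is an $\RCD(-K,\infty)$ space, not a single point, where $\mu$ is a probability measure of full support. The min-max values of its Laplacian are $0=\lambda_0\le\lambda_1\le\cdots$. The letter $C$ denotes universal constants.

\begin{thm}\label{main}
Let $1\le l\le k$. Let $A_0,\dots,A_l\subseteq X$ be Borel sets with $\mu(A_i)\ge\kappa>0$ and $d(A_i,A_j)\ge\rho>0$ for $i\ne j$, and put $\theta:=(l+1)\kappa$. Then
\begin{equation}\label{eq:main}
\sqrt{\lambda_k}\le \frac{C}{\rho}\Big(\frac kl\,(1-\theta)+\log\frac1\theta\Big)+C\,\frac kl\sqrt K .
\end{equation}
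For $K=0$ this is optimal: for every $k\ge l\ge1$ and $\theta\in(0,1)$ there is a compact example in which the reverse inequality holds with $C=1/8$.
\end{thm}

The condition $\RCD(-K,\infty)$ means Ricci curvature at least $-K$, with no bound on the dimension (see Section \ref{prelim}). For $K=0$ it covers weighted manifolds of nonnegative Bakry--\'Emery curvature, convex domains with the Neumann condition, log-concave measures, and the weighted compact Alexandrov spaces satisfying $\mathrm{CD}(0,\infty)$ that are considered in \cite{F16}.

Let $K=0$ for the following comparison. The bound $\lambda_k\le C\rho^{-2}\log^2(1/\kappa)$ is due to Gromov and V.~Milman \cite{GM} for $k=l=1$, and to Chung, Grigor'yan and Yau \cite{CGY} for $k=l$. It needs no curvature assumption, and it was refined in \cite{GH,FS}. For $l<k$, Funano \cite[Theorem 1.1]{F16} obtained
\begin{equation}\label{eq:old}
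\lambda_k\le C^{\,k-l+1}\rho^{-2}\log^2(1/\kappa).
\end{equation}
Liu's inequality $\lambda_k\le Ck^2\lambda_1$ \cite{Liu} allows one to replace $C^{k-l+1}$ by $Ck^2$. To our knowledge the smaller of these two factors was the best dimension-free one available. Since $1-\theta\le\log(1/\theta)\le\log(1/\kappa)$, Theorem \ref{main} gives the factor $C(k/l)^2$. It also shows that the index ratio and the logarithm add rather than multiply, and that the logarithm depends only on $(l+1)\kappa$.

The motivation for \eqref{eq:old} was the conjecture that $\lambda_{k+1}\le C\lambda_k$ under $\mathrm{CD}(0,\infty)$ \cite[Conjecture 4.1]{F16}. We prove it in two stronger forms.

\begin{thm}\label{ratio}
For all $1\le l\le k$ we have $\lambda_k\le C(k/l)^2(\lambda_l+K)$.
\end{thm}

\begin{thm}\label{four}
For all $k\ge1$ we have $\lambda_{k+1}\le4\lambda_k+\frac32K$.
\end{thm}

The method also applies to the multi-way isoperimetric constants
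\[
h_k:=\inf\max_{0\le i\le k}\frac{\Per(S_i)}{\mu(S_i)},
\]
where $S_0,\dots,S_k$ run over disjoint Borel sets of positive measure.

\begin{thm}\label{iso}
For all $1\le l\le k$ we have $\max\{\sqrt{\lambda_k},h_k\}\le C(k/l)(h_l+\sqrt K)$.
\end{thm}

\begin{rem}
(1) On $[0,1]$ we have $\lambda_k=\pi^2k^2$ and $h_k=2k$. So Theorems \ref{ratio} and \ref{iso} have the optimal order for every pair $(k,l)$, and the constant $4$ in Theorem \ref{four} cannot be lowered.

(2) For $K=0$, the case $l=1$ of Theorem \ref{ratio} is Liu's inequality. For convex domains in $\R^n$, Funano proved $\lambda_{k+1}\le Cn^4\lambda_k$ \cite{F24} and $\lambda_k\le Cn^{10}(k/l)^2\lambda_l$ \cite{F26}. For the same domains Tang and Zhang \cite{TZ} proved $\lambda_2\le4\lambda_1$ and $\lambda_3\le9\lambda_1$. Section \ref{conj} explains how our proof of Theorem \ref{four} is related to theirs.

(3) On closed weighted manifolds with $K=0$, Liu \cite[Theorems 4.1 and 4.2]{Liu} proved $\sqrt{\lambda_k}\le Ckh_k$ and $h_k\le Ck\sqrt{\log(1+k)}\,h_1$, with Minkowski content as boundary measure, and left the optimal orders open. Theorem \ref{iso} removes the factors $k$ and $\sqrt{\log(1+k)}$, respectively.

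(4) For $K>0$ no bound on the diameter is needed; compare \cite[Remark 1.2(3)]{F16}.
\end{rem}

Our main tool is a splitting theorem (Theorem \ref{split}). It turns $m$ disjoint sets of isoperimetric ratio at most $H$ into $mR$ disjointly supported functions of frequency $O(RH)$, for any integer $R\ge1$. Theorems \ref{main} and \ref{iso} are derived from it in Section \ref{prfmain}, and Theorem \ref{ratio} in Section \ref{prfratio}. The proof of Theorem \ref{four} is independent of it.

\section{Preliminaries}\label{prelim}

\subsection{$\RCD$ spaces and heat flow}
A complete separable metric measure space is $\RCD(-K,\infty)$ if it satisfies $\mathrm{CD}(-K,\infty)$ and its Cheeger energy $\E(f)=\int|\nabla f|^2d\mu$ is a quadratic form \cite{AGS}. The latter is automatic for weighted Alexandrov spaces (see \cite{GKO}). Let $W^{1,2}$ be the domain of $\E$, let $\Delta\ge0$ be the associated self-adjoint operator, and let $P_t=e^{-t\Delta}$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the product and norm of $L^2(\mu)$. Sets are Borel and are taken modulo null sets where appropriate. We use the following facts from \cite{AGS}.

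The space $X$ is a length space, hence connected. The form $\E$ is a strongly local Dirichlet form, the chain and Leibniz rules hold, and $|\nabla f|=0$ a.e.\ on each level set of $f$. Bounded Lipschitz functions belong to $W^{1,2}$, with $|\nabla f|\le\operatorname{Lip}f$. The kernel of $\Delta$ consists of the constants. The semigroup $P_t$ is symmetric and Markov, with $P_t1=1$. For bounded $f$ one has $2\big(\int_0^te^{-2Ks}ds\big)|\nabla P_tf|^2\le\|f\|_\infty^2$, and therefore
\begin{equation}\label{eq:lip}
|\nabla P_tf|\le\|f\|_\infty/\sqrt t\qquad\text{if }Kt\le1/4 .
\end{equation}
In Section \ref{conj} we also use Savar\'e's estimate \cite{Sav}
\begin{equation}\label{eq:sav}
|\nabla P_tf|\le e^{Kt}P_t|\nabla f|\qquad(f\in W^{1,2}).
\end{equation}

Let $Q_t$ be the symmetric probability measure on $X\times X$ with $Q_t(A\times B)=\langle1_A,P_t1_B\rangle$. Then $\frac1{2t}\int(f(x)-f(y))^2dQ_t$ increases to $\E(f)$ as $t\downarrow0$. Hence, if $T=(T_\alpha)$ is an $L$-Lipschitz map between Euclidean spaces and $\Phi=(\phi_1,\dots,\phi_n)$ has components in $W^{1,2}$, then
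\begin{equation}\label{eq:contr}
\sum_\alpha\E(T_\alpha\circ\Phi)\le L^2\sum_j\E(\phi_j).
\end{equation}

\subsection{Perimeter}
Let $\Per(A)$ be the infimum of $\liminf\int|\nabla g_n|\,d\mu$ over all sequences $g_n\in W^{1,2}$ converging to $1_A$ in $L^1$. On a weighted manifold this is the usual weighted perimeter. We also use the heat lost by $A$ in time $t$,
\[
\Psi_t(A):=\int_A(1-P_t1_A)\,d\mu=\int_{X\setminus A}P_t1_A\,d\mu=\tfrac12\|1_A-P_t1_A\|_{1}.
\]
It is continuous for $L^1$ convergence of sets. If $\Psi_t(A)=0$, then $1_A\in\ker\Delta$, so $\mu(A)\in\{0,1\}$. The next lemma is standard; part (2) is Ledoux's argument \cite{Led}.

\begin{lem}\label{per}
\begin{enumerate}
\item If $0\le f\in W^{1,2}$ and $q\in\{1,2\}$, then
\[
\int_0^\infty\Per(\{f^q>s\})\,ds\le q\int f^{q-1}|\nabla f|\,d\mu .
\]
\item If $Kt\le1/4$, then $\Psi_t(A)\le\sqrt t\,\Per(A)$.
\end{enumerate}
\end{lem}

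\begin{proof}
(1) The functions $g_{s,\varepsilon}:=\min\{(f^q-s)_+/\varepsilon,1\}$ tend to $1_{\{f^q>s\}}$ as $\varepsilon\to0$, and $\int_0^\infty|\nabla g_{s,\varepsilon}|\,ds\le qf^{q-1}|\nabla f|$ a.e. Apply Fatou's lemma.

(2) For $g\in W^{1,2}$ and $|\psi|\le1$, \eqref{eq:lip} gives
\[
\langle\psi,g-P_tg\rangle=\int_0^t\E(P_s\psi,g)\,ds\le2\sqrt t\int|\nabla g|\,d\mu .
\]
Take the supremum over $\psi$ and let $g\to1_A$.
\end{proof}

We say that a set $S$ has \emph{ratio at most $H$} if $\mu(S)>0$ and $\Per(S)\le H\mu(S)$. Lemma \ref{per}(1) has two consequences for a nonzero $f\in W^{1,2}$.
\begin{itemize}
\item[(a)] If $f\ge0$ and $\int|\nabla f|\,d\mu\le H\int f\,d\mu$, then $\{f>0\}$ contains a set of ratio at most $H$.
\item[(b)] If $\E(f)\le r^2\|f\|^2$, then $\{f\ne0\}$ contains a set of ratio at most $2r$.
\end{itemize}

\subsection{Three counting functions}
Functions $f_i$ are called \emph{disjointly supported} if the sets $\{f_i\ne0\}$ are pairwise disjoint.

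\begin{dfn}
For $r,H>0$ we define the following numbers, which may be infinite.
\begin{itemize}
\item $N(r)$ is the dimension of the spectral subspace of $\Delta$ for $[0,r^2]$.
\item $D(r)$ is the supremum of the cardinalities of disjointly supported families of nonzero $f\in W^{1,2}$ with $\E(f)\le r^2\|f\|^2$.
\item $M(H)$ is the supremum of the cardinalities of disjoint families of sets of measure at most $1/2$ and ratio at most $H$.
\end{itemize}
\end{dfn}

Thus $\lambda_k=\inf\{r^2\mid N(r)\ge k+1\}$; the spectrum is not assumed to be discrete. Disjointly supported functions are orthogonal both in $L^2$ and for $\E$. A disjoint family contains at most one set of measure greater than $1/2$. Together with (b), these remarks give
\begin{equation}\label{eq:count}
D(r)\le N(r),\qquad M(2r)\ge D(r)-1 .
\end{equation}

\section{Proof of Theorem \ref{main}}\label{prfmain}

We first state the splitting theorem and deduce Theorems \ref{iso} and \ref{main} from it. Put $C_0:=11520$.

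\begin{thm}\label{split}
If $H>0$ and $H\ge\sqrt K$, then $D(C_0RH)\ge R\,M(H)$ for every integer $R\ge1$.
\end{thm}

Taking $R=\lfloor r/(C_0H)\rfloor$, we obtain for such $H$
\begin{equation}\label{eq:split}
N(r)\ge D(r)\ge\frac{r}{2C_0H}\,M(H)\qquad(r\ge C_0H).
\end{equation}

\begin{proof}[Proof of Theorem \ref{iso}]
If $H>h_l+\sqrt K$, then $M(H)\ge l$. With $R:=\lceil(k+1)/l\rceil\le3k/l$ we get $D(C_0RH)\ge k+1$. Hence $\sqrt{\lambda_k}\le C_0RH$, and $h_k\le2C_0RH$ by (b).
\end{proof}

\begin{proof}[Proof of \eqref{eq:main}]
Since $X$ is connected, $d(\cdot,A_i)$ takes every value in $[0,\rho]$. Since $\mu$ has full support, the preimage of each nonempty open subinterval of $[0,\rho]$ has positive measure. In particular $\theta<1$.

The sets $U_i:=\{d(\cdot,A_i)<\rho/2\}$ are disjoint. Order them so that $\mu(U_0)\le\dots\le\mu(U_l)$, and put $m:=\lceil l/2\rceil$. The numbers $\mu(U_i)-\kappa$ are nonnegative and their sum is at most $1-\theta$. For $i<m$, at least $(l+3)/2$ of the sets have measure at least $\mu(U_i)$. Therefore
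\begin{equation}\label{eq:U}
\mu(U_i)\le\frac12,\qquad\mu(U_i)-\kappa\le\frac{2(1-\theta)}{l+1}=\frac{2(1-\theta)}{\theta}\,\kappa\qquad(i<m).
\end{equation}
From now on only the indices $i<m$ are used.

\smallskip
\emph{Case 1: $\theta\ge1/2$.} The function $g_i:=(1-2d(\cdot,A_i)/\rho)_+$ satisfies
\[
\int|\nabla g_i|\,d\mu\le\frac2\rho\,(\mu(U_i)-\kappa)\le\frac{8(1-\theta)}{\rho}\int g_i\,d\mu .
\]
By (a), $M(H)\ge m$ for $H:=8(1-\theta)/\rho+\sqrt K$. Theorem \ref{split} with $R=\lceil(k+1)/m\rceil\le5k/l$ gives \eqref{eq:main}.

\smallskip
\emph{Case 2: $\theta<1/2$.} Put
\[
b:=\log_2\frac4\theta,\qquad n:=\Big\lceil2b+2+\frac kl\big(48+\rho\sqrt K\big)\Big\rceil,\qquad\delta:=\frac{\rho}{2n+2}.
\]
It suffices to show that $N(8C_0/\delta)\ge k+1$, because $8C_0/\delta$ is bounded by the right-hand side of \eqref{eq:main} for a suitable $C$. Suppose instead that $N(8C_0/\delta)\le k$. As $\delta\sqrt K\le l/k\le1$, inequality \eqref{eq:split} yields
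\begin{equation}\label{eq:M}
M(H)\le\frac{k\delta}{4}\,H\qquad\text{whenever }H>0\text{ and }\sqrt K\le H\le8/\delta .
\end{equation}

Fix $i<m$ and cut $U_i$ into shells. For $0\le j\le n$ let
\[
w_j:=\mu\big(\{j\delta\le d(\cdot,A_i)<(j+1)\delta\}\big)>0,\qquad y_j:=\lfloor\log_2w_j\rfloor,
\]
and let $w_{-1}:=0$. We have $w_0\ge\kappa$, and $w_n\le2\kappa/\theta$ by \eqref{eq:U}. Hence $y_n-y_0\le b$. To an integer interval $I=\{j_1,\dots,j_2\}\subseteq\{0,\dots,n-1\}$ we attach the function
\[
g_I:=\Big(1-\frac2\delta\dist\big(d(\cdot,A_i),[j_1\delta,(j_2+1)\delta]\big)\Big)_+ .
\]
It vanishes outside $U_i$ and satisfies
\begin{equation}\label{eq:gI}
\int|\nabla g_I|\,d\mu\le\frac2\delta\,(w_{j_1-1}+w_{j_2+1}),\qquad\int g_I\,d\mu\ge\max_{j\in I}w_j .
\end{equation}
If $I\cup I'$ is not an integer interval, then $g_I$ and $g_{I'}$ are disjointly supported.

Call $j\in\{1,\dots,n-1\}$ \emph{flat} if $y_{j-1}=y_j=y_{j+1}$. A \emph{peak} is a pair $(a,I)$, where $a\in\mathbb Z$, $I$ is a maximal interval in $\{j\mid y_j\ge a\}$, and $n\notin I$. Its \emph{height} is $p:=\max_Iy_j-a\ge0$. Let $F_i$ and $G_i$ be the numbers of flat indices and of peaks.

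\begin{claim}\label{comb}
$F_i+4G_i\ge n-1-2b$.
\end{claim}

\begin{proof}
Peaks correspond bijectively to pairs $(a,j)$ with $y_{j+1}<a\le y_j$, where $j=\max I$. Thus $G_i=\sum_j(y_j-y_{j+1})_+$, and
\[
\sum_j|y_{j+1}-y_j|=2G_i+y_n-y_0\le2G_i+b .
\]
Each nonzero increment prevents at most two indices from being flat.
\end{proof}

If $j$ is flat, then by \eqref{eq:gI} and (a) the set $\{g_{\{j\}}>0\}$ contains a set of ratio at most $8/\delta$. Flat indices of the same parity give disjoint sets. By \eqref{eq:M},
\begin{equation}\label{eq:flat}
\sum_{i<m}F_i\le2M(8/\delta)\le4k .
\end{equation}

If $(a,I)$ is a peak of height $p$, then $w_{j_1-1},w_{j_2+1}<2^a$ and $\max_Iw_j\ge2^{a+p}$. So $\{g_I>0\}$ contains a set of ratio at most $H_p:=2^{2-p}/\delta$. Distinct peaks of the same height give disjoint sets. Indeed, let $(a,I)$ and $(a',I')$ be peaks with $a\le a'$ such that $I\cup I'$ is an interval. Then $I'\subseteq I$ by maximality. If $a=a'$ the peaks coincide, and if $a<a'$ the second has strictly smaller height.

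Discard the indices $i$ that have a peak with $H_p<\sqrt K$. There are none if $K=0$, and otherwise at most $M(\sqrt K)\le k\delta\sqrt K/4\le l/4$. At least $l/4$ indices remain. By \eqref{eq:M} they have altogether at most $M(H_p)\le2^{-p}k$ peaks of height $p$, hence at most $2k$ peaks. Summing Claim \ref{comb} over these indices and using \eqref{eq:flat}, we get
\[
\frac l4\,(n-1-2b)\le4k+8k .
\]
This contradicts the choice of $n$.
\end{proof}

The optimality statement in Theorem \ref{main} follows by taking the better of the next two examples.

\begin{ex}
(1) In $X=[0,1]$ place $l+1$ intervals of length $\kappa$ with gaps $\rho=(1-\theta)/l$. Then $\rho\sqrt{\lambda_k}=\pi(k/l)(1-\theta)$.

(2) Let $X=[0,T]^{l+1}$, with density proportional to $e^{-(x_0+\dots+x_l)}$. Then $\lambda_k\ge\lambda_1=\frac14+\pi^2/T^2$. Put $\rho:=\frac12\log(1/\theta)$ and $A_i:=\{x_i\ge\rho+\max_{j\ne i}x_j\}$. These sets are $\rho$-separated. By the lack of memory of the exponential law, $\mu(A_i)\to e^{-\rho}/(l+1)>\kappa$ as $T\to\infty$. So for large $T$ the hypotheses hold, and $\rho\sqrt{\lambda_k}\ge\frac14\log(1/\theta)$.
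\end{ex}

Here is the idea behind Theorem \ref{split}. Let $B$ be a set that loses little heat, and let $u=P_tB:=P_t1_B$. If no level set of $u$ loses much less heat than $B$, then the gradient bound forces the values of $u$ to spread evenly over an interval. Tent functions of $u$ then give the required test functions. If some level set does lose much less heat, we replace $B$ by it and repeat. Different sets may need different numbers of repetitions, so we first build disjoint regions which the iteration cannot leave.

Tent functions are used in a similar way in \cite{KLLOT,Liu}. Replacing a set by a level set of its diffusion is the step of the scheme of Merriman, Bence and Osher \cite{MBO}, and Kun \cite{Kun} uses it to improve almost invariant sets in graphs.

\begin{proof}[Proof of Theorem \ref{split}]
Let $S_1,\dots,S_m$ be disjoint sets of measure at most $1/2$ and ratio at most $H$, with $m\ge1$. Put $t:=(20H)^{-2}$, $P:=P_t$ and $\Psi:=\Psi_t$. Then $Kt\le1/4$, and Lemma \ref{per}(2) gives
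\begin{equation}\label{eq:S}
\Psi(S_i)\le\mu(S_i)/20 .
\end{equation}
If $m=1$ we add the set $X\setminus S_1$, which also satisfies \eqref{eq:S}. Thus we may assume $m\ge2$; only \eqref{eq:S}, disjointness and $\mu(S_i)>0$ are used below.

\begin{claim}\label{regions}
There are disjoint sets $\Omega_1,\dots,\Omega_m$ and subsets $E_i\subseteq\Omega_i$ such that
\[
\mu(E_i)>0,\qquad\Psi(E_i)\le\mu(E_i)/17,\qquad\{P1_{\Omega_i}>2/3\}\subseteq\Omega_i .
\]
\end{claim}

\begin{proof}
For a set $A$ let $A':=A\cap\{P1_A<1/3\}$. Since $\Psi(A)=\mu(A)-\langle1_A,P1_A\rangle$,
\begin{align*}
\Psi(A\setminus A')&=\Psi(A)-\mu(A')+2\langle1_{A'},P1_A\rangle-\langle1_{A'},P1_{A'}\rangle\\
&\le\Psi(A)-\mu(A')/3 .
\end{align*}
Iterate $A\mapsto A\setminus A'$ starting from $S_i$, and let $E_i$ be the intersection of the resulting decreasing sequence. In the limit,
\[
P1_{E_i}\ge1/3\ \text{ on }E_i,\qquad\Psi(E_i)+\mu(S_i\setminus E_i)/3\le\Psi(S_i).
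\]
By \eqref{eq:S}, $\mu(E_i)\ge\frac{17}{20}\mu(S_i)$ and $\Psi(E_i)\le\mu(E_i)/17$.

Now put $\Omega_i^0:=E_i$ and $\Omega_i^{n+1}:=\Omega_i^n\cup\{P1_{\Omega_i^n}>2/3\}$. By induction, $P1_{\Omega_i^n}\ge1/3$ on $\Omega_i^n$. Suppose that $\Omega_1^n,\dots,\Omega_m^n$ are disjoint. At a point of $\Omega_i^{n+1}\cap\Omega_j^{n+1}$ with $i\neq j$, one of $P1_{\Omega_i^n}$ and $P1_{\Omega_j^n}$ exceeds $2/3$ and the other is at least $1/3$. This is impossible, as their sum is at most $1$. So the sets stay disjoint for all $n$. By monotone convergence, $\Omega_i:=\bigcup_n\Omega_i^n$ has the last required property.
\end{proof}

Fix $i$ and write $\Omega=\Omega_i$, $E=E_i$. Since $m\ge2$, we have $\mu(\Omega)<1$. Consider any $B\subseteq\Omega$ and put $u=P1_B$. Then
\begin{equation}\label{eq:trap}
\{u>2/3\}\subseteq\{P1_\Omega>2/3\}\subseteq\Omega .
\end{equation}
By Markov's inequality, $\mu(B\cap\{u\le5/6\})\le6\Psi(B)$ and $\mu(\{u>2/3\}\setminus B)\le\frac32\Psi(B)$. Hence, for $s\in[2/3,5/6]$,
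\begin{equation}\label{eq:close}
\mu(B\,\triangle\,\{u>s\})\le8\Psi(B),\qquad\mu(\{2/3<u<5/6\})\le8\Psi(B).
\end{equation}

\begin{claim}\label{stable}
There is $B\subseteq\Omega$ with $\Psi(B)>0$ such that
\[
\Psi(\{P1_B>s\})\ge\Psi(B)/2\qquad\text{for all }s\in[2/3,5/6].
\]
\end{claim}

\begin{proof}
Put $B_0:=E$. As long as the displayed inequality fails for $B_n$ at some level $s_n$, put $B_{n+1}:=\{P1_{B_n}>s_n\}$. Then $B_n\subseteq\Omega$ by \eqref{eq:trap}, and $\Psi(B_n)\le2^{-n}\Psi(E)$. By \eqref{eq:close},
\[
\sum_n\mu(B_n\triangle B_{n+1})\le16\Psi(E)\le\tfrac{16}{17}\mu(E).
\]
Therefore $0<\mu(E)/17\le\mu(B_n)\le\mu(\Omega)<1$, and in particular $\Psi(B_n)>0$. If the process never stopped, the sets $B_n$ would converge in $L^1$ to a set $B_\infty$ with $0<\mu(B_\infty)<1$ and $\Psi(B_\infty)=0$, which is impossible. Take for $B$ the last set.
\end{proof}

Let $B$ be as in Claim \ref{stable}, and put $u:=P1_B$ and $\gamma:=\Psi(B)$. Let $J=(a,a')\subseteq(2/3,5/6)$. We apply Lemma \ref{per}(2), then Lemma \ref{per}(1) to $\min\{(u-a)_+,a'-a\}$, and then \eqref{eq:lip}:
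\[
\frac\gamma2\,|J|\le\int_J\Psi(\{u>s\})\,ds\le\sqrt t\int_{\{u\in J\}}|\nabla u|\,d\mu\le\mu(\{u\in J\}).
\]
So on $(2/3,5/6)$ the law of $u$ dominates $\gamma/2$ times Lebesgue measure, while its total mass there is at most $8\gamma$ by \eqref{eq:close}.

Divide $(2/3,5/6)$ into $2R$ open intervals of length $\eta:=1/(12R)$. At least $R$ of them satisfy $\mu(\{u\in J\})\le8\gamma/R=96\eta\gamma$. For each such $J$, the function $f_J:=\dist(u,\R\setminus J)$ satisfies
\[
\E(f_J)\le\frac{96\eta\gamma}{t},\qquad\|f_J\|^2\ge\frac\gamma2\cdot\frac{\eta^3}{12}.
\]
Its Rayleigh quotient is thus at most $48^2/(t\eta^2)=(C_0RH)^2$. These $R$ functions are disjointly supported, and they vanish outside $\Omega_i$ by \eqref{eq:trap}. Letting $i$ vary gives $mR$ such functions.
\end{proof}

\section{Proof of Theorem \ref{ratio}}\label{prfratio}

To apply Theorem \ref{split} we must produce disjoint sets from eigenfunctions. Higher-order Cheeger inequalities do this, but in general they lose a factor $\sqrt{\log k}$ \cite{LOT}. We show that nothing is lost at a scale where $N$ grows slowly. At the other scales $N$ already grows as fast as we need.

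The spectral embedding and the cutoff functions below follow Lee, Oveis Gharan and Trevisan. Their result on spectral gaps \cite[Theorem 4.10]{LOT} requires a gap of order $\log^2k$. A tensor power argument lets us work with a constant gap.

\begin{lem}\label{cluster}
If $N(16r)\le16N(r)<\infty$, then $D(2^{16}r)\ge2^{-12}N(r)$.
\end{lem}

\begin{proof}
Put $n:=N(r)$, and let $\phi_1=1,\phi_2,\dots,\phi_n$ be an orthonormal basis of the spectral subspace for $[0,r^2]$. Put $\Phi:=(\phi_1,\dots,\phi_n)$, $F:=\Phi/|\Phi|$ and $\nu:=|\Phi|^2\mu$. Then
\begin{equation}\label{eq:iso}
\nu(X)=n,\qquad\int(F\cdot v)^2d\nu=1\quad\text{for every unit vector }v\in\R^n .
\end{equation}

Let $p:=128$, and let $T(z):=|z|^{1-p}z^{\otimes p}$ with $T(0):=0$. If $c$ is the cosine of the angle between $z$ and $w$, then $1-c^p\le p(1-c)$, so
\[
|T(z)-T(w)|^2=(|z|-|w|)^2+2|z||w|(1-c^p)\le p\,|z-w|^2 .
\]
By \eqref{eq:contr}, the components $f_\alpha$ of $T\circ\Phi$ satisfy $\sum\E(f_\alpha)\le pnr^2$. Also $\sum\|f_\alpha\|^2=n$. Let $\Pi$ be the spectral projection for $[0,(16r)^2]$. Then
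\[
\sum_\alpha\|f_\alpha-\Pi f_\alpha\|^2\le\frac{pnr^2}{256r^2}=\frac n2 .
\]
The operator $G:=\sum_\alpha\langle f_\alpha,\cdot\rangle f_\alpha$ has kernel $|\Phi(x)||\Phi(y)|(F(x)\cdot F(y))^p$. Since $\Pi$ has rank at most $16n$,
\[
\frac n2\le\sum_\alpha\|\Pi f_\alpha\|^2=\tr(\Pi G)\le\sqrt{16n}\,\|G\|_{\mathrm{HS}} .
\]
In other words,
\begin{equation}\label{eq:HS}
\iint(F(x)\cdot F(y))^{2p}\,d\nu(x)\,d\nu(y)\ge n/64 .
\end{equation}

Let $\angle(v,w):=\arccos|v\cdot w|$ be the distance on projective space, and put $\omega:=\pi/12$. By \eqref{eq:iso}, for $0<\alpha<\pi/2$,
\begin{equation}\label{eq:cap}
\nu(\{\angle(F,v)\le\alpha\})\le\cos^{-2}\alpha .
\end{equation}
Put $\beta(x):=\nu(\{\angle(F,F(x))\le\omega\})$, so that $\beta\le2$. We have $\cos^2\omega<15/16$. By \eqref{eq:iso}, the pairs at angle greater than $\omega$ therefore contribute at most $(15/16)^{127}n\le n/128$ to \eqref{eq:HS}. Hence $\int\beta\,d\nu\ge n/128$, and the set $Y:=\{\beta\ge1/256\}$ has $\nu(Y)\ge n/512$.

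Choose a maximal family $v_1,\dots,v_m\in F(Y)$ with pairwise angles greater than $4\omega=\pi/3$. By maximality and \eqref{eq:cap}, $\nu(Y)\le4m$, so $m\ge2^{-11}n$. The functions
\[
\psi_i(z):=\big(|z\cdot v_i|-|z|\cos2\omega\big)_+
\]
are $2$-Lipschitz and disjointly supported. So $(\psi_1,\dots,\psi_m)$ is $\sqrt8$-Lipschitz, and by \eqref{eq:contr} the disjointly supported functions $g_i:=\psi_i\circ\Phi$ satisfy
\[
\sum_i\E(g_i)\le8nr^2\le2^{14}mr^2 .
\]
As $v_i\in F(Y)$, we have $\|g_i\|^2\ge(\cos\omega-\cos2\omega)^2/256\ge2^{-16}$. Thus at least $m/2$ of the $g_i$ satisfy $\E(g_i)\le2^{15}r^2\le2^{31}r^2\|g_i\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ratio}]
Let $r>\sqrt{\lambda_l+K}$, so that $N(r)\ge l+1\ge2$. We claim that
\begin{equation}\label{eq:growth}
N(s)\ge c_0\,\frac sr\,N(r)\quad\text{for all }s\ge r,\qquad c_0:=2^{-31}/C_0 .
\end{equation}
With $s=c_0^{-1}(k/l)r$ this gives $N(s)\ge k+1$, that is, $\sqrt{\lambda_k}\le s$. The theorem follows by letting $r\downarrow\sqrt{\lambda_l+K}$.

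To prove \eqref{eq:growth} we may assume $N(s)<\infty$. Put $r_j:=16^jr$. Let $j\ge0$ be the first index for which $r_{j+1}>s$ or $N(r_{j+1})\le16N(r_j)$. Then $r_j\le s$ and
\begin{equation}\label{eq:rj}
N(r_j)\ge(r_j/r)\,N(r).
\end{equation}
If $s<2^{17}C_0r_j$, then \eqref{eq:growth} follows from \eqref{eq:rj} and $N(s)\ge N(r_j)$.

Otherwise $r_{j+1}\le s$, so Lemma \ref{cluster} applies at $r_j$. Moreover $D(r_j)\ge2$, as one sees from the positive and negative parts of a nonconstant eigenfunction. By \eqref{eq:count},
\[
M(2^{17}r_j)\ge\max\{1,\,2^{-12}N(r_j)-1\}\ge2^{-13}N(r_j).
\]
Now \eqref{eq:split} with $H=2^{17}r_j$ gives $N(s)\ge c_0(s/r_j)N(r_j)$, and \eqref{eq:rj} completes the proof.
\end{proof}

\section{Funano's conjecture}\label{conj}

Theorem \ref{ratio} already proves the conjecture. To obtain the constant $4$ we study the square of an eigenfunction. Tang and Zhang \cite{TZ} do so for the first eigenfunction of a convex domain, and the inequality \eqref{eq:boch} below is, in their setting, \cite[Lemma 2.1]{TZ}. They then project away the constants and the first eigenspace. We use instead a cubic polynomial that is nonnegative on the whole interval $[0,\lambda_k]$, so that the lower eigenvalues do no harm.

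In our generality eigenfunctions need not be bounded. The following lemma supplies the required integrability.

\begin{lem}\label{sub}
Let $0\le v\in L^2$ and $b\ge0$ satisfy $P_tv\ge e^{-bt}v$ for all $t>0$. Suppose that $N(r)<\infty$ for some $r$ with $r^2>\frac43b$. Then $v,v^2\in W^{1,2}$ and $\E(v^2)\le\frac43b\|v^2\|^2$.
\end{lem}

\begin{proof}
For $0\le\psi\in L^2$ we have $t^{-1}\langle v-P_tv,\psi\rangle\le b\langle v,\psi\rangle$. The choice $\psi=v$ shows that $v\in W^{1,2}$. Hence $\E(v,\psi)\le b\langle v,\psi\rangle$ for $0\le\psi\in W^{1,2}$. Put $v_n:=\min\{v,n\}$ and $f_n:=vv_n$. Then
\begin{align*}
\E(f_n)&=4\int_{\{v<n\}}v^2|\nabla v|^2d\mu+n^2\int_{\{v\ge n\}}|\nabla v|^2d\mu\\
&\le\tfrac43\,\E(v,vv_n^2)\le\tfrac43b\,\|f_n\|^2 .
\end{align*}
So the finite-rank spectral projection $\Pi$ for $[0,r^2]$ satisfies
\[
\|\Pi f_n\|^2\ge\Big(1-\frac{4b}{3r^2}\Big)\|f_n\|^2 .
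\]
Suppose that $\|f_n\|\to\infty$. Since $\|f_n\|_1\le\|v\|^2$, the functions $f_n/\|f_n\|$ tend to $0$ in $L^1$, and therefore weakly in $L^2$. This contradicts the last inequality. Thus $v^2\in L^2$ and $f_n\to v^2$ in $L^2$. The lemma follows from the lower semicontinuity of $\E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
Put $\lambda:=\lambda_k$ and $x_0:=4\lambda+\frac32K$, and suppose that $\lambda_{k+1}>x_0$. Then the spectrum below $\lambda_{k+1}$ consists of the eigenvalues $\lambda_0,\dots,\lambda_k$. So the whole spectrum lies in $[0,\lambda]\cup(x_0,\infty)$, and $\lambda>0$ because $\ker\Delta$ is one-dimensional. Let $\phi\neq0$ satisfy $\Delta\phi=\lambda\phi$, and put $\Gamma:=|\nabla\phi|^2$.

We have $P_t|\phi|\ge e^{-\lambda t}|\phi|$, and $P_t|\nabla\phi|\ge e^{-(\lambda+K)t}|\nabla\phi|$ by \eqref{eq:sav}. Since $\frac43(\lambda+K)<\lambda_{k+1}$, Lemma \ref{sub} applies to $|\phi|$ and to $|\nabla\phi|$. It gives $\phi^2,\Gamma\in W^{1,2}$ and
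\begin{equation}\label{eq:boch}
\E(\Gamma)\le\tfrac43(\lambda+K)\|\Gamma\|^2 .
\end{equation}

Let $\psi\in W^{1,2}$ be bounded. Test the eigenvalue equation with $\psi\max\{-n,\min\{\phi,n\}\}$ and let $n\to\infty$. Because $\phi|\nabla\phi|\in L^2$, we obtain $\lambda\langle\phi^2,\psi\rangle=\langle\Gamma,\psi\rangle+\frac12\E(\phi^2,\psi)$. Such $\psi$ are dense in $W^{1,2}$, so $\phi^2$ is in the domain of $\Delta$ and
\begin{equation}\label{eq:sq}
(2\lambda-\Delta)\phi^2=2\Gamma .
\end{equation}
Pairing this with $\phi^2$ and using $4\langle\Gamma,\phi^2\rangle=\E(\phi^2)$ gives $\E(\phi^2)=\frac43\lambda\|\phi^2\|^2$.

Let $\sigma$ be the spectral measure of $\phi^2$. By \eqref{eq:sq} the spectral measure of $2\Gamma$ is $(x-2\lambda)^2\sigma$, so $\sigma$ has a finite third moment. The last identity and \eqref{eq:boch} read
\[
\int\big(x-\tfrac43\lambda\big)\,d\sigma=0,\qquad\int(x-2\lambda)^2\big(x-\tfrac43(\lambda+K)\big)\,d\sigma\le0 .
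\]
Subtracting $4\lambda(\lambda+K)$ times the first relation from the second, we find
\[
\int x\,q(x)\,d\sigma(x)\le0,\qquad q(x):=x^2-\tfrac43(4\lambda+K)(x-\lambda).
\]
Clearly $q>0$ on $(0,\lambda]$. Also $q(x_0)=K^2/4\ge0$ and $q$ is strictly increasing on $[x_0,\infty)$, so $q>0$ on $(x_0,\infty)$. Hence $\sigma$ is concentrated at $0$. This contradicts $\int x\,d\sigma=\frac43\lambda\|\phi^2\|^2>0$.
\end{proof}

\begin{rem}
In \cite[Section 4]{F16} it is proposed to prove the conjecture through the following converse statement: if any $k+1$ sets of measure at least $\kappa$ include two at distance at most $L^{-1}\log(1/\kappa)$, for every $\kappa$, then $\lambda_k\ge L^2/C$. This is false for $\RCD(0,\infty)$ spaces. For the standard Gaussian measure on $\R^k$ we have $\lambda_k=1$, and any two sets of measure at least $\kappa$ are within distance $\sqrt{8\log(1/\kappa)}$. Since $k+1$ such sets can be disjoint only if $\kappa\le1/(k+1)$, the hypothesis holds with $L^2=\log(k+1)/8$.
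\end{rem}

We have not determined the best numerical constants in Theorems \ref{main}, \ref{ratio} and \ref{iso}. For Theorem \ref{ratio} the interval suggests the following.

\begin{ques}
Does $\lambda_k\le\lceil k/l\rceil^2\lambda_l$ hold on every $\RCD(0,\infty)$ probability space?
\end{ques}

Theorem \ref{ratio} gives this up to a universal factor, and Theorem \ref{four} gives it exactly for $k=l+1$. For convex domains and $l=1$ it is the conjecture $\lambda_k\le k^2\lambda_1$, which is proved in \cite{TZ} for $k\le3$.

\end{document}
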